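\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\jac}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{A limit law for the discrepancy of quadratic polynomials mod 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The discrepancy of $N$ independent random points, multiplied by $\sqrt N$, has a limit distribution, and Kesten determined the typical discrepancy of the multiples of a random real number. We settle the first non-linear case. For every fixed $\beta$ and random $\alpha$, the discrepancy of $\alpha n^2+\beta n$ mod 1, multiplied by $\sqrt N$, converges in distribution. The limit has a tail of order $R^{-4}$ for rational $\beta$, and of order $R^{-6}$ for irrational $\beta$. This follows from an analogue of Donsker's theorem, whose limit process has the covariance of the Brownian bridge but is not Gaussian. For random $\alpha$ and $\beta$, we show that Gaussian fluctuations return in shrinking intervals of length $N^{-o(1)}$.
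\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi$ be a real polynomial with an irrational non-constant coefficient. By Weyl's theorem \cite{Weyl}, the \emph{discrepancy}
\begin{equation}
D_N(\varphi)=\sup_{A}\left|\frac{\#\{1\le n\le N\mid \varphi(n)\in A+\Z\}}{N}-|A|\right|
\end{equation}
tends to zero. The supremum is taken over all intervals of length at most one, so $D_N$ does not depend on the constant term of $\varphi$. Suppose now that the leading coefficient is random. How large is $D_N$, and does it obey a limit law?

The answer is classical in two situations. For independent uniform points in place of the $\varphi(n)$, Donsker's theorem shows that $\sqrt N D_N$ converges in distribution to the range of a Brownian bridge \cite{Billingsley}. For linear polynomials the discrepancy is much smaller, and the limit is deterministic.

\begin{thm}[Kesten \cite{Kesten64}]
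For $\varphi(z)=\alpha z$, the function $ND_N(\varphi)/(\log N\log\log N)$ of $\alpha\in[0,1]$ converges in measure to $2/\pi^2$.
\end{thm}

Kesten also found a Cauchy law for the error in a single interval \cite{Kesten60}. See Dolgopyat and Fayad \cite{DF} for a survey of the higher-dimensional theory.

Much less is known in higher degree. Baker \cite{Baker} proved that $D_N(\alpha z^2)\ll N^{-1/2}(\log N)^{3/2+\epsilon}$ for almost every $\alpha$, and Aistleitner and Larcher \cite{AL} showed that the exponent $1/2$ is correct for the dilates of any non-linear integer polynomial. The Erd\H{o}s--Tur\'an inequality bounds the mean of $D_N$ by $O(N^{-1/2}\log N)$. We are not aware of a limit law for the discrepancy in any degree greater than one.

In degree two, the limit law of a single exponential sum is well understood. We write $e(x)=\exp(2\pi ix)$.

\begin{thm}[Jurkat--van Horne \cite{JvH}, Marklof \cite{Marklof}, Cellarosi--Marklof \cite{CM}]\label{thm:theta}
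Let $\alpha$ be random with an absolutely continuous law, and let $\beta$ be an integer or irrational. Then $N^{-1/2}|\sum_{n\le N}e(\alpha n^2+\beta n)|$ has a limit distribution. It is independent of the law of $\alpha$, and is the same for all irrational $\beta$. As $R\to\infty$, its mass on $(R,\infty)$ is $\asymp R^{-4}$ if $\beta\in\Z$, and $\asymp R^{-6}$ if $\beta$ is irrational.
\end{thm}

There are related results for skew translations \cite{GM} and for quadratic forms in several variables \cite{GMO}. The discrepancy, however, involves the sums of $e(h\varphi(n))$ for all $h$ up to $\sqrt N$, and the triangle inequality gives the same bound for every dyadic range of $h$. Our main result shows that only bounded $h$ matter. From now on
\begin{equation}\label{eq:phi}
\varphi(z)=\alpha z^2+\beta z+\gamma .
\end{equation}
We put $\kappa=4$ if $\beta$ is rational and $\kappa=6$ otherwise.

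\begin{thm}\label{thm:main}
Fix $\beta\in\R$. There is a probability measure $P_\beta$ on $[0,\infty)$ such that, for any absolutely continuous probability measure $\lambda$ on $\R$ and any bounded continuous function $g$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\int g\big(\sqrt N D_N(\varphi)\big)\,d\lambda(\alpha)=\int g\,dP_\beta .
\end{equation}
The measure $P_\beta$ is the same for all irrational $\beta$, and
\begin{equation}\label{eq:tail}
P_\beta\big((R,\infty)\big)\asymp_\beta R^{-\kappa}\qquad(R\ge1).
\end{equation}
Moreover, for $0<\ell<4$,
\begin{equation}\label{eq:moments}
\lim_{N\to\infty}N^{\ell/2}\int_0^1D_N(\varphi)^\ell\,d\alpha=\int R^\ell\,dP_\beta(R).
\end{equation}
\end{thm}

No Diophantine condition on $\beta$ is needed. In particular, the mean discrepancy of $\alpha n^2$ is asymptotic to a positive constant times $N^{-1/2}$.

Theorem \ref{thm:main} comes from a limit theorem for the \emph{empirical process}
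\begin{equation}
Z_N(x)=\frac{\#\{1\le n\le N\mid \{\varphi(n)\}\le x\}-Nx}{\sqrt N},\qquad 0\le x\le1,
\end{equation}
which satisfies $\sqrt ND_N=\sup Z_N-\inf Z_N$.

\begin{thm}\label{thm:process}
Fix $\beta\in\R$. Let $\alpha$ have an absolutely continuous law $\lambda$, and let $\gamma$ be independent and uniform in $[0,1]$. Then $Z_N$ converges in distribution, in the Skorokhod space $D[0,1]$, to a process $Z$. The law of $Z$ is independent of $\lambda$, and is the same for all irrational $\beta$. Its paths are almost surely H\"older continuous of every order less than $1/2$, and
\[
\E Z(x)=0,\qquad \E Z(x)Z(y)=\min(x,y)-xy .
\]
\end{thm}

Thus $Z$ agrees with the Brownian bridge to second order, but by \eqref{eq:tail} it is not Gaussian. The difference disappears in short intervals.

\begin{thm}\label{thm:short}
Let $\delta=\delta_N\to0$ with $\log\delta_N/\log N\to0$. Then for any interval $A\subset\R$,
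\[
\operatorname{meas}\big\{\gamma\in[0,1]\mid \delta^{-1/2}Z_N(\delta)\in A\big\}\longrightarrow\frac1{\sqrt{2\pi}}\int_Ae^{-t^2/2}\,dt
\]
in measure with respect to $(\alpha,\beta)\in[0,1]^2$.
\end{thm}

The proof is given in Appendix \ref{app:short}. The range of $\delta$ corresponds to that in the theorem of Hughes and Rudnick on lattice points in thin annuli \cite{HR}. Our method does not reach $\delta=N^{-c}$. In particular it does not address the conjectured Poisson statistics at the scale $\delta\asymp1/N$, for which see \cite{Sinai,RS,LRT}.

There is a parallel with quadratic residues. For $\varphi(z)=z^2/p$ and $N=p$ prime, the discrepancy is essentially a maximal sum of Legendre symbols. Montgomery and Vaughan \cite{MV} bounded the moments of such sums, and Hussain and Lamzouri \cite{HL} identified their limit process as a Fourier series with random multiplicative coefficients. A random multiplicative function is also present in $Z$, see Proposition \ref{prop:low}. It is the source of both the sharp upper bound in \eqref{eq:tail} and Theorem \ref{thm:short}.

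The numbers $\varphi(n)$ mod 1 are the eigenphases of a quantum particle on a ring threaded by a magnetic flux, and $Z_N$ is the fluctuating part of their counting function. In this language, the spectrum resembles a random sample in the windows of Theorem \ref{thm:short}, while its global fluctuations retain the arithmetic of the system.

\section{Outline of the proof: Truncation and Farey equidistribution}

For $h\in\Z$ define the theta sum
\[
\Theta_h=\frac1{\sqrt N}\sum_{n=1}^Ne(h\varphi(n)),
\]
so that $\Theta_{-h}=\overline{\Theta_h}$. Truncating the Fourier series of an indicator function leads to the approximation
\begin{equation}\label{eq:ZH}
Z_N^H(x)=\sum_{0<|h|\le H}\frac{1-e(-hx)}{2\pi ih}\,\Theta_h .
\end{equation}
The central estimate saves a power of $H$, with no loss in $N$. Put $s=1/60$.

\begin{prop}\label{prop:high}
For $1\le H\le N^{2/3}$, any $\beta,\gamma\in\R$ and any complex numbers $|c_h|\le1$,
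\[
\int_0^1\sup_x\Big|\sum_{1\le h\le H}c_h\Theta_h\,e(hx)\Big|\,d\alpha\ll H^{1-s},
\]
with an absolute implied constant.
\end{prop}

\begin{cor}\label{cor:high}
Under the same assumptions, $\int_0^1\|Z_N-Z_N^H\|_\infty\,d\alpha\ll H^{-s}$.
\end{cor}

A second moment is just too weak to control the supremum, and the fourth moment over all $\alpha$ can diverge as $N\to\infty$. In Section \ref{sec:high} we take the fourth moment only over Farey arcs with denominator close to $N\sqrt H$, where Kloosterman's refinement of the circle method applies.

It then remains to treat finitely many frequencies. If $\beta$ is rational, let $r$ be the least positive even integer with $r\beta/2\in\Z$. Otherwise let $r=1$.

\begin{prop}\label{prop:low}
Under the assumptions of Theorem \ref{thm:process}, there is a random sequence $(\Theta_h^*)_{h\ge1}$ such that $(\Theta_h)_{1\le h\le H}$ converges in distribution to $(\Theta^*_h)_{1\le h\le H}$ for every $H$. Its law is independent of $\lambda$, and is the same for all irrational $\beta$. Furthermore,
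\begin{equation}\label{eq:twist}
(\chi(h)\Theta_h^*)_{h\ge1}\quad\text{has the same law as}\quad(\Theta_h^*)_{h\ge1}
\end{equation}
for every completely multiplicative $\chi:\mathbb N\to\{\pm1\}$ with $\chi(p)=1$ for all primes $p\mid r$.
\end{prop}

This is proved in Section \ref{sec:farey}. We transform each $\Theta_h$ at a Farey fraction next to $\alpha$, and show that the parameters of the transformed sums equidistribute. For a single sum, this use of Farey fractions and Kloosterman sums goes back to \cite{JvH}; see also \cite{DM}. The linear term is tracked by two torus coordinates attached to each fraction, as in Marklof and Yesha \cite[Proposition 2.3]{MY}. We need congruence conditions and a Jacobi symbol in addition, and give a direct proof of the required equidistribution.

\section{Background}

\subsection{Gauss sums}
Let $G(a,m;q)=\sum_{y\bmod q}e((ay^2+my)/q)$. Squaring out gives
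\begin{equation}\label{eq:Gbound}
|G(a,m;q)|^2\le q\,(2a,q).
\end{equation}
In what follows $a$ and $q$ are coprime, and $b$ is an integer with
\[
ab\equiv-1\pmod q .
\]
A bar denotes the inverse modulo the relevant denominator. Suppose that $h\ge1$ and $q=q_1q_2$ with $(q_1,2hq_2)=1$. By the Chinese remainder theorem, $G(ah,m;q)=G(ahq_2,m;q_1)\,G(ahq_1,m;q_2)$. Completing the square in the first factor yields
\begin{equation}\label{eq:Gsplit}
G(ah,m;q)=\iota(q_1)\sqrt{q_1}\jac{ahq_2}{q_1}e\!\left(\frac{b\,\overline{4hq_2}\,m^2}{q_1}\right)G(ahq_1,m;q_2).
\end{equation}
Here $\iota(q_1)=1$ or $i$ according as $q_1\equiv1$ or $3\pmod 4$.

\subsection{Theta sums}
For a real bounded function $f$ vanishing outside $(0,1]$, put
\[
\Theta_h(f)=\frac1{\sqrt N}\sum_nf\Big(\frac nN\Big)e(h\varphi(n)),\qquad I_f(y,z)=\int_0^1f(t)\,e(yt^2+zt)\,dt .
\]
For $h\ne0$, orthogonality gives
\begin{equation}\label{eq:L2}
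\int_0^1|\Theta_h(f)|^2\,d\alpha=\frac1N\sum_nf(n/N)^2 .
\end{equation}

We use the sharp form of Weyl's inequality \cite{FJK,Vaughan}: if $q\le N$ and $|q\alpha-a|\le1/N$, then
\[
\Theta_1\ll(q/N+N|q\alpha-a|)^{-1/2},
\]
uniformly in $\beta$. Combining this with Dirichlet's theorem, and using that $\alpha\mapsto h\alpha$ preserves Lebesgue measure mod 1, we obtain
\begin{equation}\label{eq:weak4}
\operatorname{meas}\{\alpha\in[0,1]\mid|\Theta_h|>R\}\ll R^{-4},
\end{equation}
uniformly in $h\neq0$, $\beta$ and $N$.

Suppose next that $f$ is smooth, with $\|f^{(k)}\|_\infty\ll_kM^k$ for some $M\ge1$. Integration by parts shows that, for every $A>0$,
\begin{equation}\label{eq:I}
|I_f(y,z)|+|\partial_zI_f(y,z)|\ll_A\Big(1+\frac{|z|}{M+|y|}\Big)^{-A}.
\end{equation}

\begin{lem}\label{lem:transform}
Write $\alpha=a/q+w/N^2$ and $q\beta/2=j+\xi$, with $j\in\Z$ and $0\le\xi<1$. Put $\eta=bj/q$ and $\zeta=\gamma+bj^2/q$. Then, for smooth $f$,
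\[
\Theta_h(f)=e(h\zeta)\,\frac{\sqrt N}q\sum_{m\in\Z}e(m\eta)\,G(ah,m;q)\,I_f\Big(hw,\frac Nq(2h\xi-m)\Big).
\]
\end{lem}

\begin{proof}
Poisson summation in residue classes mod $q$ gives
\[
\Theta_h(f)=e(h\gamma)\frac{\sqrt N}q\sum_{m'\in\Z}G(ah,m';q)\,I_f\big(hw,N(h\beta-m'/q)\big).
\]
Put $m'=2jh+m$. Since $a(y+bj)^2+2j(y+bj)\equiv ay^2+bj^2\pmod q$, the substitution $y\mapsto y+bj$ shows that
\[
G(ah,2jh+m;q)=e\big((hbj^2+mbj)/q\big)\,G(ah,m;q).\qedhere
\]
\end{proof}

\section{The high frequencies}\label{sec:high}

\subsection{Proof of Proposition \ref{prop:high}}
By \eqref{eq:L2} we may assume that $H$ is large. Set
\[
M=H^{1/30},\qquad L=H^{1/2},\qquad Q=NL .
\]

\emph{Step 1: Preliminary reductions.}
Choose a smooth $0\le f\le1$, supported in $(0,1)$ and equal to $1$ on $[1/M,1-1/M]$, with $\|f^{(k)}\|_\infty\ll_kM^k$. By \eqref{eq:L2}, replacing each $\Theta_h$ by $\Theta_h(f)$ changes the integral by $O(HM^{-1/2})$.

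To each $\alpha$ attach the reduced fraction $a/q$ of least denominator with $|q\alpha-a|\le1/Q$. Then $q\le Q$, and each value of $q$ is taken on a set of measure at most $2/Q$. Let $\mathcal E_h$ be the set of $\alpha$ for which $q\le Q/M$ or $(h,q)>M$. We have
\[
\sum_{h\le H}\operatorname{meas}\mathcal E_h\le\frac{2H}M+\sum_{d>M}\frac Hd\cdot\frac2d\ll\frac HM .
\]
By \eqref{eq:L2} and the Cauchy--Schwarz inequality, deleting the term $h$ on $\mathcal E_h$, for every $h$, costs another $O(HM^{-1/2})$.

We may thus assume $Q/M<q\le Q$ and $(h,q)\le M$. Then $|\alpha-a/q|\le M/Q^2$, and so $|hw|\le M$ in Lemma \ref{lem:transform}. By \eqref{eq:Gbound} and \eqref{eq:I}, the terms with $|m-2h\xi|>M^2L$ contribute $O(H^{-10})$ to $\Theta_h(f)$. It therefore suffices to bound the mean of $\sup_{x,y}|B(x,y)|$, where
\[
B(x,y)=\frac{\sqrt N}q\sum_{\substack{1\le h\le H\\(h,q)\le M}}\ \sum_{|m-2h\xi|\le M^2L}c_h\,G(ah,m;q)\,I_f\Big(hw,\frac Nq(2h\xi-m)\Big)e(hx+my).
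\]
The supremum has absorbed $\zeta$ and $\eta$. Note that $\xi$ depends on $q$ but not on $a$.

\emph{Step 2: The fourth moment.}
The trigonometric polynomial $B^2$ has $O(M^2HL)$ frequencies. Hence, by Cauchy--Schwarz and Parseval,
\begin{equation}\label{eq:nik}
\sup|B|^4\ll M^2HL\int_0^1\!\!\int_0^1|B|^4\,dx\,dy .
\end{equation}
The double integral is a sum over quadruples $\mathbf h,\mathbf m$ in the above ranges with
\begin{equation}\label{eq:linear}
h_1+h_2=h_3+h_4,\qquad m_1+m_2=m_3+m_4 .
\end{equation}
Keep $q$ and $w$ fixed and sum over all reduced residues $a$ mod $q$. This produces
\[
T=\sum_aG(ah_1,m_1;q)\,G(ah_2,m_2;q)\,\overline{G(ah_3,m_3;q)\,G(ah_4,m_4;q)} .
\]
Let $\Pi=h_1h_2h_3h_4$, and define the integer
\[
E=\Pi\left(\frac{m_1^2}{h_1}+\frac{m_2^2}{h_2}-\frac{m_3^2}{h_3}-\frac{m_4^2}{h_4}\right).
\]
Write $q=q_1q_2$, where $q_1$ is the largest divisor of $q$ coprime to $2\Pi$, and insert \eqref{eq:Gsplit}. The symbol $\jac a{q_1}$ occurs four times and disappears. The sum over $a$ mod $q_1$ is then a Ramanujan sum, of modulus at most $(q_1,E)$. We bound the sum over $a$ mod $q_2$ by \eqref{eq:Gbound}, and obtain
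\[
|T|\le q_1^2\,(q_1,E)\cdot q_2(2Mq_2)^2=4M^2q^3\,\frac{(q_1,E)}{q_1}.
\]
Now use $|I_f|\le1$ and integrate \eqref{eq:nik} over $|\alpha-a/q|\le M/Q^2$. Since $HN^2=Q^2$,
\begin{equation}\label{eq:fourth}
\int_{q>Q/M}\sup|B|^4\,d\alpha\ll\frac{M^6L}{Q}\sum_{q\le Q}\ \sum_{\mathbf h,\mathbf m}\frac{(q_1,E)}{q_1}.
\end{equation}
The inner sum runs over the solutions of \eqref{eq:linear} with $1\le h_i\le H$ and $|m_i-2h_i\xi|\le M^2L$. In particular $|m_i|\le3H$.

\emph{Step 3: The terms with $E=0$.}
Fix $q$. By \eqref{eq:linear} and the identity
\[
\frac{m_1^2}{h_1}+\frac{m_2^2}{h_2}=\frac{(m_1+m_2)^2}{h_1+h_2}+\frac{(m_1h_2-m_2h_1)^2}{h_1h_2(h_1+h_2)},
\]
the equation $E=0$ is equivalent to
\[
h_3h_4(m_1h_2-m_2h_1)^2=h_1h_2(m_3h_4-m_4h_3)^2 .
\]
Thus $\mathbf h,m_1,m_2$ leave at most two choices for $(m_3,m_4)$. Moreover, either $\Pi$ is a square or $m_1h_2=m_2h_1$.

In the first case the divisor bound gives $O(H^{2+\epsilon})$ choices for $\mathbf h$, and there are $O(M^4L^2)$ choices for $(m_1,m_2)$. In the second case there are $O(H^{2+\epsilon})$ choices for $(h_1,h_2,m_1,m_2)$, and at most $H$ for $(h_3,h_4)$. So there are $O(M^4H^{3+\epsilon})$ solutions for each $q$. They contribute $O(M^{10}H^{7/2+\epsilon})$ to \eqref{eq:fourth}.

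\emph{Step 4: The terms with $E\ne0$.}
Cover $[0,1]$ by $O(L)$ intervals of length $1/L$. As $\xi$ ranges over one of these, with $\mathbf h$ fixed, each $m_i$ stays in an interval of length $O(M^2L)$. Hence the number of tuples $(\mathbf h,\mathbf m)$ that occur for at least one $q$ is
\[
\ll H^3L(M^2L)^3=M^6H^5 .
\]
Fix such a tuple. There are $O(N^\epsilon)$ integers $q_2\le Q$ composed of primes dividing $2\Pi$. Since $0<|E|\ll H^5$, we also have
\[
\sum_{q_1\le Q}\frac{(q_1,E)}{q_1}\ll\tau(|E|)\log Q\ll N^\epsilon ,
\]
where $\tau$ is the divisor function. The contribution to \eqref{eq:fourth} is therefore $O(M^{12}H^5N^{-1+2\epsilon})$. This is $O(M^{12}H^{7/2+3\epsilon})$, because $N\ge H^{3/2}$.

By H\"older's inequality, the integral in the proposition is
\[
\ll HM^{-1/2}+M^3H^{7/8+\epsilon}\ll H^{1-1/60}
\]
for a sufficiently small fixed $\epsilon$. \qed

\subsection{Proof of Corollary \ref{cor:high}}
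Let $\psi(y)=\{y\}-1/2$. For $0\le x<1$,
\[
Z_N(x)=-\frac1{\sqrt N}\sum_{n=1}^N\big(\psi(x-\varphi(n))+\psi(\varphi(n))\big).
\]
Put $J=\lfloor N^{2/3}\rfloor$. By a theorem of Vaaler \cite{Vaaler}, there are coefficients $a_h=-1/(2\pi ih)+O(1/J)$ and $b_h=O(1/J)$ such that, for all real $y$,
\[
\Big|\psi(y)-\sum_{0<|h|\le J}a_he(hy)\Big|\le\sum_{|h|\le J}b_he(hy).
\]
We insert this and compare with \eqref{eq:ZH}. By Proposition \ref{prop:high}, the coefficients $1/(2\pi ih)$ in a dyadic range $|h|\asymp H'$, with $H<|h|\le J$, contribute $O((H')^{-s})$ to the mean of $\|Z_N-Z_N^H\|_\infty$. The coefficients of size $O(1/J)$ with $h\neq0$ contribute $O(J^{-s})$, and $b_0$ contributes $O(\sqrt N/J)$. The total is $O(H^{-s})$. \qed

\section{An equidistribution result for Farey fractions}\label{sec:farey}

\subsection{Coordinates on the Farey intervals}
For $\alpha\in[0,1)$, let $a/q\le\alpha<a'/b$ be its neighbours in the Farey sequence of order $N$. Then $ab\equiv-1\pmod q$, and the interval has length $1/(qb)$. These intervals correspond bijectively to the coprime pairs $(q,b)$ with $q,b\le N<q+b$. Put
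\[
u=q/N,\qquad v=b/N,\qquad w=N^2(\alpha-a/q)\in[0,1/(uv)) .
\]

Fix an even integer $P\ge 2$. Write $q=q_1q_2$, where $q_1$ is the largest divisor of $q$ coprime to $P$, and define
\[
K=4Pq_2,\qquad c=q_1\bmod K,\qquad\rho=b\,\overline{q_1}\bmod K,\qquad\sigma=\jac{aq_2}{q_1}.
\]
We call $(q_2,c,\rho)$ the \emph{class} of $(q,b)$. Here $q_2$ is composed of primes dividing $P$, and $c,\rho$ are residues mod $K$ with $(c,K)=1$ and $(\rho,q_2)=1$.

Let $h$ be a positive divisor of $P$. In \eqref{eq:Gsplit} we substitute
\[
\frac{\overline{4hq_2}}{q_1}\equiv\frac1{4hq}-\frac{\overline{q_1}}{4hq_2}\pmod1,\qquad aq_1\equiv-\overline\rho\pmod{q_2}.
\]
The symbol $\jac h{q_1}$ depends only on $q_1$ mod $4h$. Lemma \ref{lem:transform} therefore takes the form
\begin{equation}\label{eq:F}
\Theta_h(f)=\sigma\jac hc\,e(h\zeta)\,F_h ,
\end{equation}
where
\[
F_h=\frac{\iota(c)}{\sqrt{uq_2}}\sum_{m\in\Z}G(-\overline\rho h,m;q_2)\,e\Big(m\eta+\frac{m^2v}{4hu}-\frac{m^2\rho}{4hq_2}\Big)I_f\Big(hw,\frac{2h\xi-m}u\Big).
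\]
For a fixed class, $F_h$ is a smooth function of $(u,v,w,\xi,\eta)$ in the region $u>0$. As such, \emph{it depends on $c$ only through $c$ mod $4$}. We also have
\begin{equation}\label{eq:xieta}
\xi=\{q\beta/2\},\qquad\eta\equiv b\beta/2-\xi v/u\pmod1 .
\end{equation}

\begin{lem}\label{lem:bad}
For $0<\epsilon<1/2$, the set of $\alpha\in[0,1)$ with $\min(u,v)<\epsilon$ or $q_2>\epsilon^{-4}$ has measure $O(P^2\epsilon)$.
\end{lem}

\begin{proof}
For each $q$ there are at most $q$ values of $b$. If $u<\epsilon$ then $b>N/2$, so these intervals have total length at most $2\epsilon$. The same holds for $v<\epsilon$. Among the remaining intervals, each $q$ accounts for a length of at most $1/(\epsilon N)$. Finally, the number of $q\le N$ with $q_2>\epsilon^{-4}$ is at most
\[
N\epsilon^2\prod_{p\mid P}(1-p^{-1/2})^{-1}\le N\epsilon^2P^2 .\qedhere
\]
\end{proof}

Let $\T=\R/\Z$.

\begin{lem}\label{lem:equi}
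Let $\mathcal R\subset(0,1]^2$ be a rectangle with sides parallel to the axes and positive area. Let $\mathcal A$ be the set of coprime pairs $(q,b)\in N\mathcal R$ in a given class.
\begin{enumerate}
\item[(i)] For $N\ge2$, with an absolute implied constant,
\[
\#\mathcal A=\frac{|\mathcal R|N^2}{q_2K^2}\prod_{p\nmid P}(1-p^{-2})+O(N\log N).
\]
\item[(ii)] As $N\to\infty$, the points $(a/q,\sigma)$ attached to $\mathcal A$ become uniformly distributed in $\T\times\{\pm1\}$. If $\beta$ is irrational, the points $(a/q,\sigma,q\beta/2,b\beta/2)$ become uniformly distributed in $\T\times\{\pm1\}\times\T^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The conditions on $(q_1,b)$ are $q_1\equiv c$ and $b\equiv c\rho\pmod K$, together with $(q_1,b)=1$. Part (i) follows by M\"obius inversion over the common divisors $d$ of $q_1$ and $b$, all of which are coprime to $P$.

For (ii) we apply Weyl's criterion to
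\[
S=\sum_{(q,b)\in\mathcal A}\sigma^\nu\,e\Big(\frac{k_0a}q+\frac{k_1q\beta}2+\frac{k_2b\beta}2\Big),\qquad\nu\in\{0,1\}.
\]
Suppose first that $(\nu,k_0)\neq(0,0)$. All but $o(N)$ integers $q\le N$ have a prime factor $p>(\log N)^4$ with $p^2\nmid q$. Fix such a $q$. For large $N$ we have $p\mid q_1$ and $p>|k_0|$. For any $l\in\Z$, the complete sum
\[
\sum_{b\bmod q,\ (b,q)=1}\sigma^\nu e\big((k_0a+lb)/q\big)
\]
factors by the Chinese remainder theorem. Its factor at $p$ is a Gauss, Kloosterman or Sali\'e sum, of modulus at most $2\sqrt p$ \cite{Weil}. So the complete sum has modulus at most $2q/\sqrt p$.

Detect the congruence $b\equiv c\rho\pmod K$ by additive characters, and complete the sum over $b$. For every real $\theta$ we have $\sum_{l\bmod q}\min(N,\|\theta-l/q\|^{-1})\ll N\log N$. Hence our $q$ contributes $O(p^{-1/2}N\log N)=O(N/\log N)$, and $S=o(N^2)$.

Suppose next that $(\nu,k_0)=(0,0)$, $(k_1,k_2)\ne(0,0)$, and $\beta$ is irrational. We use M\"obius inversion as in (i). Each $d$ gives a product of two geometric sums, one of which is bounded as $N\to\infty$. The terms with $d>d_0$ contribute $O(N^2/d_0)$ in total. Again $S=o(N^2)$.
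\end{proof}

\subsection{Proof of Proposition \ref{prop:low}}
Fix $H$ and take $P=2rH!$. We regard $\lambda$ as a measure on $\T$. By approximation in total variation, we may assume that it has a continuous density $\lambda'$.

Let $f$ be smooth and supported in $(0,1)$, and let $\Phi$ be a bounded continuous function on $\mathbb C^H$. The variable $\zeta$ is uniform mod 1 and independent of $\alpha$. By \eqref{eq:F}, the expectation of $\Phi((\Theta_h(f))_{h\le H})$ equals
\[
\frac1{N^2}\sum_{(q,b)}\int_0^{1/(uv)}\!\!\int_0^1\Phi\Big(\Big(\sigma\jac hce(h\zeta)F_h\Big)_{h\le H}\Big)\lambda'\Big(\frac aq+\frac w{N^2}\Big)\,d\zeta\,dw .
\]
By Lemma \ref{lem:bad} we may restrict to $u,v\ge\epsilon$ and $q_2\le\epsilon^{-4}$, with an error $O(\epsilon)$ uniformly in $N$. Finitely many classes remain, and the density may be replaced by $\lambda'(a/q)$ with an error $o(1)$.

Suppose that $\beta$ is irrational. By \eqref{eq:xieta}, the summand in each class is a bounded function of $(u,v,a/q,\sigma,q\beta/2,b\beta/2)$, continuous outside the null set $\xi=0$. By Lemma \ref{lem:equi} the sum converges to the corresponding integral. This integral does not involve $\beta$, and it involves $\lambda$ only through the factor $\int\lambda'=1$. If $\beta$ is rational, then $q\beta/2$ and $b\beta/2$ are constant mod 1 on each class, and the same argument applies to $(u,v,a/q,\sigma)$. The laws are tight by \eqref{eq:L2}. Letting $\epsilon\to0$, we obtain convergence in distribution of $(\Theta_h(f))_{h\le H}$.

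Now let $\chi$ be as in the proposition. By quadratic reciprocity and the Chinese remainder theorem, there is a positive integer $t$, coprime to $P$, with
\[
t\equiv1\pmod{4r},\qquad\jac pt=\chi(p)\quad\text{for all }p\mid P .
\]
The map $(q_2,c,\rho)\mapsto(q_2,tc,\rho)$ permutes the classes, and preserves their densities in Lemma \ref{lem:equi}(i). It does not change the functions $F_h$. For rational $\beta$ it also preserves the values of $q\beta/2$ and $b\beta/2$ mod 1. Its only effect on the limiting integral is to multiply $\jac hc$ by $\chi(h)$. So the limit law has the symmetry \eqref{eq:twist}.

Finally, \eqref{eq:L2} gives
\[
\lim_{N\to\infty}\int_0^1|\Theta_h-\Theta_h(f)|^2\,d\alpha=\int_0^1(1-f)^2 .
\]
As $f\to1$ in $L^2[0,1]$, the limit laws just constructed form a Cauchy family in the Prokhorov metric. Their limit is the limit law of $(\Theta_h)_{h\le H}$, and it inherits all the stated properties. These laws are consistent as $H$ varies, and so define $(\Theta_h^*)_{h\ge1}$. \qed

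\section{Proof of the main theorems}

Put $\Theta^*_{-h}=\overline{\Theta_h^*}$, and define $Z^H$ by \eqref{eq:ZH} with $\Theta_h^*$ in place of $\Theta_h$. We have
\begin{equation}\label{eq:weakk}
\PP(|\Theta_h^*|>R)\ll R^{-\kappa}\qquad\text{uniformly in }h\ge1 .
\end{equation}
For rational $\beta$ this follows from \eqref{eq:weak4}. For irrational $\beta$ it follows from Theorem \ref{thm:theta}, applied to $(h\alpha,h\beta)$.

For $H=1,2,4,\ldots$ let
\[
W_H=\sup_x\Big|\sum_{H\le h<2H}\frac{\Theta_h^*}he(-hx)\Big| .
\]

\begin{lem}\label{lem:blocks}
For $0\le\theta<1/2$ we have $\PP\big(\sum_HH^\theta W_H>R\big)\ll_{\theta,\beta}R^{-\kappa}$.
\end{lem}

\begin{proof}
Let $\chi$ be completely multiplicative, with $\chi(p)=1$ for $p\mid r$. At all other primes let its values be independent uniform signs, independent of $(\Theta_h^*)$. By \eqref{eq:twist} we may replace $\Theta^*_h$ by $\chi(h)\Theta_h^*$ in the definition of $W_H$.

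Every $h$ is uniquely of the form $dk$, where $d$ is square-free and coprime to $r$, and $k$ lies in the set $\mathcal K$ of positive integers with even valuation at every prime $p\nmid r$. Then $\chi(h)=\chi(d)$, and $\#(\mathcal K\cap[1,X])\ll_r\sqrt X$.

Fix an even integer $\ell>6$ with $\theta+2/\ell<1/2$. Bonami's inequality \cite{Bonami} states that
\[
\Big(\E_\chi\Big|\sum_d\chi(d)A_d\Big|^\ell\Big)^{2/\ell}\le\sum_d(\ell-1)^{\omega(d)}|A_d|^2 ,
\]
where $\omega(d)$ is the number of prime factors of $d$. If $B$ is a trigonometric polynomial with frequencies in $[H,2H)$, then $B^{\ell/2}$ has at most $\ell H$ frequencies, and so $\sup|B|^\ell\le\ell H\int_0^1|B|^\ell$. Together with the divisor bound, these facts give
\[
(\E_\chi W_H^\ell)^{1/\ell}\ll H^{2/\ell}Y_H,\qquad Y_H^2=\frac1{H^2}\sum_{d<2H}\Big(\sum_{k\in\mathcal K,\ dk<2H}|\Theta^*_{dk}|\Big)^2 .
\]
The weak spaces $L^{\kappa,\infty}$ and $L^{\kappa/2,\infty}$ are normable, since $\kappa/2>1$. So \eqref{eq:weakk} implies
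\[
\|Y_H^2\|_{\kappa/2,\infty}\ll\frac1{H^2}\sum_{d<2H}\frac Hd\ll\frac{\log2H}H .
\]
Thus $Y=\sum_HH^{\theta+2/\ell}Y_H$ belongs to $L^{\kappa,\infty}$. Conditionally on $(\Theta^*_h)$, the $L^\ell$ norm of $\sum_HH^\theta W_H$ is $O(Y)$. By Markov's inequality, the probability in the lemma is
\[
\ll\E\min\big(1,(Y/R)^\ell\big)\ll R^{-\kappa},
\]
where the last step uses $\ell>\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:process}}
By Lemma \ref{lem:blocks}, the functions $Z^{2^k-1}$ converge uniformly to a continuous function $Z$, almost surely. The lemma also gives $W_H=O(H^{-\theta})$ almost surely, for every $\theta<1/2$. By Bernstein's inequality for the derivative of a trigonometric polynomial,
\[
|Z(x)-Z(y)|\ll\sum_HW_H\min(1,H|x-y|),
\]
which proves the H\"older continuity.

For fixed $H$, Proposition \ref{prop:low} shows that $Z_N^H$ converges in distribution to $Z^H$ in $C[0,1]$. Since $\lambda$ is absolutely continuous, Corollary \ref{cor:high} gives
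\[
\lim_{H\to\infty}\limsup_{N\to\infty}\PP\big(\|Z_N-Z_N^H\|_\infty>\epsilon\big)=0
\]
for every $\epsilon>0$. Therefore $Z_N$ converges in distribution to $Z$, by \cite[Theorem 3.2]{Billingsley}. The assertions about $\lambda$ and $\beta$ carry over from Proposition \ref{prop:low}.

To find the covariance, take $\alpha$ uniform in $[0,1]$. The $\Theta_h$ with $h\ne0$ are then orthonormal with mean zero, by \eqref{eq:L2} and the average over $\gamma$. They are bounded in $L^3$ by \eqref{eq:weak4}, so the $\Theta_h^*$ are also orthonormal with mean zero. The coefficients in \eqref{eq:ZH} are the Fourier coefficients of $\mathbf 1_{[0,x]}-x$. Parseval's identity now gives $\E Z(x)Z(y)=\min(x,y)-xy$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Since $D_N$ does not depend on $\gamma$, we may take $\gamma$ uniform. The functional $z\mapsto\sup z-\inf z$ is continuous on $D[0,1]$. Hence \eqref{eq:main} holds, with $P_\beta$ the law of
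\[
D=\sup Z-\inf Z .
\]

The upper bound in \eqref{eq:tail} is Lemma \ref{lem:blocks} with $\theta=0$. For the lower bound, note that $\int_0^1Z(x)e(hx)\,dx=-\Theta_h^*/(2\pi ih)$, and hence $D\ge|\Theta_h^*|/(2\pi h)$. Take $h=r$. Then $h\beta$ is an integer or irrational, and Theorem \ref{thm:theta} gives the required bound.

Finally let $1<\ell<\ell'<4$, and let $U$ be the supremum in Proposition \ref{prop:high}. With respect to $d\alpha$ we have $\|U\|_1\ll H^{1-s}$, and $\|U\|_{\ell'}\ll H$ by \eqref{eq:weak4}. H\"older's inequality gives $\|U\|_\ell\ll H^{1-s'}$ for some $s'>0$. The proof of Corollary \ref{cor:high}, with $H=1$, then shows that $\|Z_N\|_\infty$ is bounded in $L^\ell$, uniformly in $N$. This holds for every $\ell<4$, so \eqref{eq:moments} follows from \eqref{eq:main} by uniform integrability. \qed

\appendix

\section{Gaussian fluctuations in short intervals}\label{app:short}

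In this appendix $\alpha,\beta,\gamma$ are independent and uniform mod 1. Fix $R>1$, and a smooth function $0\le f\le1$ supported in $(0,1)$ with $\int_0^1(1-f)^2\le1/R$. Define the truncated sums
\[
T_h=\Psi(\Theta_h(f)),\qquad\Psi(z)=z\min(1,R/|z|).
\]
The function $\Psi$ is bounded and Lipschitz, and commutes with rotations and with conjugation. We first prove a quantitative form of the symmetry \eqref{eq:twist}.

\begin{lem}\label{lem:nonsquare}
For $k\ge1$ there are $C,c_0>0$ with the following property. Suppose that $0<|h_i|\le H$, that $h_1+\dots+h_{2k}=0$, and that $\Pi=|h_1\cdots h_{2k}|$ is not a square. Then
\[
\E\,T_{h_1}\cdots T_{h_{2k}}\ll_{k,R,f}H^CN^{-c_0}.
\]
\end{lem}

\begin{proof}
Use the coordinates of Section \ref{sec:farey} with $P=2\Pi$, and put $F_{-h}=\overline{F_h}$. The factors $\sigma$ and $e(h\zeta)$ in \eqref{eq:F} cancel in the product, so
\[
\prod_iT_{h_i}=\jac\Pi c\prod_i\Psi(F_{h_i}).
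\]
By Lemma \ref{lem:bad} we may assume that $u,v\ge\epsilon$ and $q_2\le\epsilon^{-4}$, with an error $O(P^2\epsilon)$. Below, $\Lambda$ denotes a quantity that is $O((H/\epsilon)^{C_1})$, with $C_1$ depending only on $k$. By \eqref{eq:I}, each $F_{h_i}$ and its first derivatives in $u,v,\eta$ are bounded by $\Lambda$.

We may take $\beta$ uniform in $[0,2)$. For fixed $\alpha$, the variables $j$ and $\xi$ of Lemma \ref{lem:transform} are then independent and uniform in $\{0,\ldots,q-1\}$ and $[0,1)$. Thus $\eta$ is uniform in $q^{-1}\Z/\Z$. Replacing it by a uniform variable in $\T$ costs $\Lambda/N$. After integration over $w,\xi,\eta$ we are left with
\[
\frac1{N^2}\sum_{(q,b)}\jac\Pi c\,\Phi(u,v;q_2,\rho,c\bmod4),
\]
where the supremum of $\Phi$ and its Lipschitz constant in $(u,v)$ are at most $\Lambda$.

Cut the range of $(u,v)$ into squares of side $N^{-1/3}$. Discard those that meet its boundary, and freeze $(u,v)$ on each of the others. This costs $\Lambda N^{-1/3}$. Now apply Lemma \ref{lem:equi}(i) to each square and each class. There are at most $\Lambda$ classes, so the total error is $\Lambda N^{-1/3}\log N$.

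The main terms cancel. Indeed, $\Pi$ is a positive non-square, so there is a $t\equiv1\pmod4$, coprime to $P$, with $\jac\Pi t=-1$. The permutation $c\mapsto tc$ then changes the sign of every main term. Taking $\epsilon$ to be a sufficiently small fixed power of $1/N$ completes the proof.
\end{proof}

Call a tuple of integers \emph{paired} if its indices can be partitioned into pairs $\{i,j\}$ with $h_i=-h_j$. The next lemma is a variant of the counting results of Benatar, Nishry and Rodgers \cite{BNR} for polynomials with random multiplicative coefficients. We also follow their use of moments.

\begin{lem}\label{lem:square}
Fix $k\ge1$. There are $o(H^k)$ tuples $(h_1,\ldots,h_{2k})$ with $H/R^2\le|h_i|\le H$ for which $|h_1\cdots h_{2k}|$ is a square, $h_1+\dots+h_k=0$, and $(h_1,\ldots,h_k)$ is not paired.
\end{lem}

\begin{proof}
At each prime, an even number of the $h_i$ have odd valuation. Pairing these indices, we can write
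\[
|h_i|=s_i^2\prod_{j\ne i}g_{ij},\qquad g_{ij}=g_{ji},
\]
with positive integers $s_i,g_{ij}$. Restrict each of these variables to a dyadic interval. This gives $(\log H)^{O(1)}$ boxes. A box that contains a solution has at most $H^k$ points, because $\prod_i s_i\prod_{i<j}g_{ij}=|h_1\cdots h_{2k}|^{1/2}$.

Call a variable large if its interval has length greater than $H^{1/(4k+4)}$. For large $H$, every $h_i$ involves a large variable. Fix the signs of the $h_i$ and the values of the other variables. Then $h_1+\dots+h_k$ is a polynomial of bounded degree in the large variables. If this polynomial is non-zero, it vanishes on a proportion $O(H^{-1/(4k+4)})$ of their values, which is acceptable.

If it is zero, then the monomial of each $h_i$ with $i\le k$ equals the monomial of some other $h_j$ with $j\le k$. The only variable shared by $h_i$ and $h_j$ is $g_{ij}$, and it occurs in no third term. So the monomial is $g_{ij}$, and $h_i=-h_j$. Thus $(h_1,\ldots,h_k)$ is paired, which was excluded.
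\end{proof}

\subsection{Proof of Theorem \ref{thm:short}}
In $L^2(d\gamma)$ we have
\[
X:=\delta^{-1/2}Z_N(\delta)=\sum_{h\ne0}c_h\Theta_h,\qquad c_h=\frac{1-e(-h\delta)}{2\pi ih\sqrt\delta}.
\]
Here $\sum|c_h|^2=1-\delta$ and $|c_h|^2\le\min(\delta,\delta^{-1}h^{-2})$.

We first show that
\[
V:=\int_0^1X^2\,d\gamma=\sum_{h\neq0}|c_h|^2|\Theta_h|^2
\]
tends to $1$ in $L^2$. Its mean is $1-\delta$. For $h,h'\ge1$, the covariance of $|\Theta_h|^2$ and $|\Theta_{h'}|^2$ is $N^{-2}$ times the number of solutions in $[1,N]^4$ of
\[
h(n_1-n_2)=h'(n_3-n_4)\ne0,\qquad n_1+n_2=n_3+n_4 .
\]
It is therefore at most $4(h,h')/\max(h,h')$. For each $h$ this exceeds $\epsilon$ for only $O(\epsilon^{-2})$ values of $h'$. Hence the variance of $V$ is $O(\epsilon+\delta\epsilon^{-2})$ for every $\epsilon>0$, as required.

Now put $H=R/\delta$ and
\[
X'=\sum_{H/R^2\le|h|\le H}c_hT_h,\qquad V'=\int_0^1(X')^2\,d\gamma\le R^2 .
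\]
Both $\Theta_h$ and $T_h$ depend on $\gamma$ only through the factor $e(h\gamma)$. Also $\E|\Theta_h(f)|^4\le2$, since the sum and the sum of squares of two integers determine them up to order. With \eqref{eq:L2} this gives
\begin{equation}\label{eq:approx}
\limsup_{N\to\infty}\E|X-X'|^2\ll R^{-1},\qquad\limsup_{N\to\infty}\E|V'-1|\ll R^{-1/2}.
\end{equation}

Consider the moment
\[
\int_0^1(X')^k\,d\gamma=\sum_{h_1+\dots+h_k=0}\ \prod_{i=1}^kc_{h_i}T_{h_i}.
\]
The paired tuples contribute $\mu_k(V')^{k/2}+O_{k,R}(\delta)$, where $\mu_k$ is the $k$th moment of a standard normal variable. The error accounts for the tuples with more than one pairing.

Let $U_k$ be the contribution of the other tuples, and expand $\E|U_k|^2$ as a sum over $2k$-tuples. Those for which $|h_1\cdots h_{2k}|$ is a square contribute $o(\delta^kH^k)=o(1)$, by Lemma \ref{lem:square}. The rest contribute $O(H^{C+2k}N^{-c_0})$, by Lemma \ref{lem:nonsquare}. This too is $o(1)$, because $H=N^{o(1)}$.

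Thus $\int_0^1(X')^k\,d\gamma-\mu_k(V')^{k/2}\to0$ in probability, for every $k$. Since $V'$ is bounded, Taylor's formula gives
\[
\int_0^1e^{itX'}\,d\gamma-e^{-t^2V'/2}\to0
\]
in probability, for every real $t$. Letting $R\to\infty$ and using \eqref{eq:approx}, we conclude that $\int_0^1e^{itX}\,d\gamma\to e^{-t^2/2}$ in probability. The theorem follows from L\'evy's continuity theorem. \qed

\end{document}
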